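\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{topsep=2pt,label=\normalfont(\roman*)}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}

\title{\'Etale Slices and Complete Reducibility in Good Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

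\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of good characteristic $p$. We prove Luna's \'etale slice theorem for the action of $G$ on $G^n$ by simultaneous conjugation, under a necessary separability condition in type $A$. We deduce a linear description of the non-$G$-completely reducible subgroups of $G$. For any group $X$, the conjugacy classes of homomorphisms $X\to G$ with a given semisimplification $\rho_0$ are the orbits of the centraliser of $\rho_0$ on the zeros of a polynomial map, from the nullcone of $H^1(X,\Lie G)$ to $H^2(X,\Lie G)$. Centralisers correspond to stabilisers. It follows that the centraliser of every subgroup of $G$ has a Levi decomposition with a $G$-completely reducible Levi factor, and that such a factor is unique up to conjugacy. This property characterises the good primes.
\end{abstract}

\tableofcontents

\section{Introduction}

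Let $G$ be a connected reductive algebraic group with Lie algebra $\g$, over an algebraically closed field $K$ of characteristic $p>0$. Serre \cite{Ser} calls a subgroup of $G$ \emph{$G$-completely reducible} ($G$-cr) if each parabolic subgroup containing it has a Levi subgroup containing it, and \emph{$G$-irreducible} if no proper parabolic subgroup contains it. Every homomorphism $\rho\colon X\to G$ has a \emph{semisimplification} $\rho_0$, whose image is $G$-cr. It is obtained by choosing a parabolic subgroup $P=QL$ which is minimal subject to containing $\rho(X)$, and projecting to $L$. The study of the subgroups of $G$ therefore has two parts: find the $G$-cr subgroups, and find the homomorphisms with a given semisimplification.

This paper concerns the second part. It has been carried out for connected reductive subgroups of $F_4$ by Stewart \cite{Ste}, and for connected reductive subgroups of all exceptional groups in good characteristic by Litterick and Thomas \cite{LT}; see \cite{LST,LT2} for later work. In these papers the non-abelian cohomology set $H^1(X,Q)$ is approximated for each parabolic subgroup in turn. The fusion of the resulting classes in $G$, and their centralisers, are then found by separate calculations in each case.

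In characteristic zero there is a general solution. Luna's slice theorem \cite{Luna} shows that near a closed orbit, the action of $G$ on $G^n$ by simultaneous conjugation is modelled on a linear action of the stabiliser. The proof needs the stabiliser to be linearly reductive, and for general affine varieties the theorem is false in characteristic $p$ \cite[\S3.1]{BGM}. Bardsley and Richardson \cite{BR} showed that it survives for a separable closed orbit whose tangent space has a complement invariant under the stabiliser. Slices were obtained for general linear groups, in the setting of quivers, by Domokos and Zubkov \cite{DZ}, and for modules of low height by Balaji, Deligne and Parameswaran \cite{BDP}. For the adjoint module, low height means $p>2h_G-2$, where $h_G$ is the Coxeter number. This is $p\ge 59$ for $E_8$, and it excludes every prime at which non-$G$-cr connected reductive subgroups exist.

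We show that good characteristic is enough. Recall that $p$ is \emph{good} for $G$ if it divides no coefficient of the highest root of any simple factor, and \emph{very good} if in addition no factor has type $A_{mp-1}$. Call $G$ \emph{standard} if a finite chain of separable isogenies, in either direction, joins it to a direct product of general linear groups and simple groups for which $p$ is very good. All the groups $GL_n$ are standard, as are all simple groups of types other than $A$ in good characteristic. Strongly \'etale morphisms are defined in Section \ref{sec:notation}.

\begin{maintheorem}\label{thm:slice}
Let $G$ be standard, and let $\by\in G^n$ have closed orbit and stabiliser $D$. Let $N$ be the normal space to the orbit at $\by$. Then there is a smooth, affine, locally closed, $D$-stable subvariety $\Sigma$ of $G^n$ containing $\by$, and a $D$-morphism $\Sigma\to N$ sending $\by$ to $0$, such that
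\[ G\times^D\Sigma\longrightarrow G^n \qquad\text{and}\qquad \Sigma\longrightarrow N \]
are strongly \'etale. If $G$ is simple and $p$ is not very good, this conclusion fails for some $n$ and $\by$.
\end{maintheorem}

The next theorem replaces the sets $H^1(X,Q)$, for all parabolic subgroups at once, by a single linear representation. It accounts for fusion and centralisers as well. The \emph{nullcone} of a rational $D$-module is the set of vectors $v$ with $\lim_{t\to0}\lambda(t)v=0$ for some cocharacter $\lambda$ of $D$.

\begin{maintheorem}\label{thm:linear}
Let $G$ be standard, let $X$ be an abstract group or a linear algebraic group, and let $\rho_0\colon X\to G$ be a homomorphism with $G$-cr image. Put $D=C_G(\rho_0(X))$, and let $\cN$ be the nullcone of the $D$-module $H^1(X,\g)$. There is a $D$-equivariant polynomial map
\[ \omega\colon H^1(X,\g)\longrightarrow H^2(X,\g), \]
without constant or linear term, and for each $v\in\cN$ with $\omega(v)=0$ there is a homomorphism $\rho_v\colon X\to G$, equal to $\rho_0$ for $v=0$, such that the following hold.
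\begin{enumerate}
\item A homomorphism $X\to G$ has semisimplification $\rho_0$ if and only if it is conjugate to some $\rho_v$.
\item For $g\in G$, we have $g\rho_vg^{-1}=\rho_w$ if and only if $g\in D$ and $gv=w$. In particular, $C_G(\rho_v(X))$ is the stabiliser of $v$ in $D$.
\item The image of $\rho_v$ is non-$G$-cr if and only if $v\ne0$.
\end{enumerate}
\end{maintheorem}

In characteristic zero, Mostow \cite{Mos} proved that every linear algebraic group has a Levi factor, and that every reductive subgroup is conjugate into it. Both statements fail in characteristic $p$. We show that they remain true for centralisers, with `reductive' replaced by `$G$-cr'. Here $G$ need not be standard and the centraliser need not be connected.

\begin{maintheorem}\label{thm:levi}
Suppose that $p$ is good for $G$. Let $H$ be any subgroup of $G$, and put $C=C_G(H)$.
\begin{enumerate}
\item There is a $G$-cr subgroup $M$ such that $C=R_u(C)\rtimes M$. More precisely, $R_u(C)=C\cap Q$ and $M=C\cap L$ for some parabolic subgroup $P=QL$ containing $C$.
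\item Every $G$-cr subgroup of $C$ is $R_u(C)$-conjugate to a subgroup of $M$.
\end{enumerate}
If $p$ is bad for $G$, then \textup{(i)} fails for some $H$.
\end{maintheorem}

When $H$ is generated by one unipotent element, the existence of a Levi factor is part of the theory of associated cocharacters \cite{Pre,MS}. For $G=GL_n$ the theorem is a form of the Wedderburn--Malcev theorem. Litterick and Thomas \cite[\S1]{LT} observed that for each non-$G$-cr subgroup in their classification, a particular reductive subgroup complements the unipotent radical of the connected centraliser, and they knew of no general explanation. Theorem \ref{thm:levi} explains why a complement exists, although in general it need not have the form found there.

All three theorems rest on the following property of the adjoint module.

\begin{maintheorem}\label{thm:tensor}
Let $G$ be standard, let $J$ be a $G$-cr subgroup, and put $D=C_G(J)$. Then as a module for $J\times D$ we have $\g\cong\bigoplus_i U_i\otimes W_i$, where each $U_i$ is a $J$-module and each $W_i$ is a $D$-module.
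\end{maintheorem}

Neither $J$ nor $D$ need act semisimply on $\g$. Theorem \ref{thm:tensor} is elementary for classical groups, and its content lies in the exceptional types. There we use the fact that a maximal torus of $D$ is the connected centre of a Levi subgroup of $G$. (Over $\mathbb C$, subalgebras with this property are the basis of Rubenthaler's work on dual pairs \cite{Rub}.) This bounds the weights of $D$ on $\g$ in terms of the coefficients of the highest root, all of which are less than a good prime. A short case analysis then shows that one of $D^\circ$ and $C_G(D^\circ)^\circ$ acts semisimply, apart from one configuration in $E_7$ with $p=5$, which we treat directly. We use the classification of nilpotent classes, but no classification of reductive subgroups of exceptional groups.

Theorem \ref{thm:slice} then follows by the method of \cite{Luna,BR}. For Theorem \ref{thm:linear} we combine the slice with an equivariant version of Kuranishi's construction from deformation theory (see \cite{GM}), in which a formal group law takes the place of the exponential map.

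We turn to some consequences. The first extends to subgroups the fact that the centraliser of an element also centralises its semisimple part. In characteristic zero this corresponds to Richardson's Levi decomposition of tuples \cite{Ric}.

\begin{maincorollary}\label{cor:jordan}
Suppose that $p$ is good for $G$. Let $X$ be a closed subgroup of $G$, and let $P$ be minimal among parabolic subgroups containing $X$. Then $P$ has a Levi subgroup $L$ such that $C_G(X)$ centralises the projection of $X$ to $L$.
\end{maincorollary}

By a \emph{centraliser in $G$} we mean the centraliser of some subgroup of $G$. Part (ii) of the next result generalises the decomposition of a module into multiples of pairwise non-isomorphic indecomposable modules.

\begin{maincorollary}\label{cor:reductive}
Suppose that $p$ is good for $G$.
\begin{enumerate}
\item A centraliser in $G$ is $G$-cr if and only if it is reductive.
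\item Let $H$ and $M$ be as in Theorem \ref{thm:levi}. Then $C_G(M)$ is a reductive centraliser containing $H$, and every reductive centraliser containing $H$ contains a $C_G(H)$-conjugate of $C_G(M)$.
\item There are finitely many conjugacy classes of reductive centralisers in $G$.
\end{enumerate}
\end{maincorollary}

Finally, the slices pass to representation schemes, and so describe character varieties \'etale locally.

\begin{maincorollary}\label{cor:character}
Let $G$ be standard, let $\Gamma$ be a finitely generated group, and let $\rho_0\colon\Gamma\to G$ have $G$-cr image with centraliser $D$. Then $\rho_0$ lies in an affine, locally closed, $D$-stable subscheme $\Sigma_\Gamma$ of $\Hom(\Gamma,G)$ such that $G\times^D\Sigma_\Gamma\to\Hom(\Gamma,G)$ is strongly \'etale.
\end{maincorollary}

\begin{remark}
To obtain an explicit list of subgroups from Theorem \ref{thm:linear}, one must still compute $H^1(X,\g)$, the zeros of $\omega$ and the orbits of $D$. Section \ref{sec:examples} does this for three classes from \cite{LT}. Our results do not address the classification problem in bad characteristic.
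\end{remark}

\section{Notation}\label{sec:notation}

Algebraic groups are smooth and are identified with their $K$-points. A reductive subgroup need not be connected, while simple subgroups are connected. If $X$ is an algebraic group then its homomorphisms and cochains are morphisms of varieties, and cohomology means rational cohomology. We write $L'$ for the derived subgroup of a Levi subgroup $L$, and $V^H$ for the fixed points of $H$ on $V$.

Simple roots are numbered as in Bourbaki. A string $a_1\ldots a_l$ denotes a dominant weight, or the irreducible module with that highest weight. For type $A_1$ we write $V(m)$ for the irreducible module of highest weight $m$, and $\chi_m$ for the character of the corresponding Weyl module.

A cocharacter $\lambda$ of $G$ gives a grading $\g=\bigoplus_j\g(j)$ and a parabolic subgroup $P_\lambda=Q_\lambda L_\lambda$. Here $L_\lambda$ is the centraliser of $\lambda$, and $Q_\lambda=R_u(P_\lambda)$ has Lie algebra $\g({\ge}1)=\bigoplus_{j\ge1}\g(j)$. For $j\ge1$ let $Q_\lambda(j)$ be the product of the root subgroups of $\lambda$-weight at least $j$. Then $Q_\lambda(j)/Q_\lambda(j+1)$ is central in $Q_\lambda/Q_\lambda(j+1)$. If $\rho_0\colon X\to G$ has $G$-cr image, we say that $\rho$ \emph{has semisimplification $\rho_0$} if some conjugate of $\rho$ has image in some $P_\lambda$ and projects to $\rho_0$ in $L_\lambda$.

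Let $R$ be a reductive group acting on affine schemes $V$ and $V'$ of finite type over $K$, and write $V\git R=\operatorname{Spec}K[V]^R$. An $R$-morphism $V\to V'$ is \emph{strongly \'etale} if $V\git R\to V'\git R$ is \'etale and
\[ V\longrightarrow (V\git R)\times_{V'\git R}V' \]
is an isomorphism. For $f\in K[V]$, let $V_f$ be the open set where $f\ne0$. A map between possibly infinite-dimensional vector spaces is \emph{homogeneous polynomial of degree $m$} if this holds on every finite-dimensional subspace. A \emph{polynomial map} is a finite sum of such maps.

\section{Preliminary Results}\label{sec:prelim}

\subsection{Complete reducibility and closed orbits}

Fix an embedding $G\le GL(V)$. A \emph{generic tuple} for a subgroup $H$ is a tuple $\by\in H^n$ whose entries span the same subspace of $\End(V)$ as $H$ does. One exists with $n=(\dim V)^2$. It has the same centraliser as $H$, both in $G$ and in $\g$.

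\begin{lemma}\label{lem:gcr}
Let $J$ be a subgroup of $G$.
\begin{enumerate}
\item If $J$ is closed and $G$-cr, then it is reductive, and $C_G(J)$ and all closed normal subgroups of $J$ are $G$-cr.
\item If $J$ is $G$-cr and $S$ is a maximal torus of $C_G(J)$, then $J$ is $C_G(S)$-irreducible. Conversely, an $L$-irreducible subgroup of a Levi subgroup $L$ is $G$-cr.
\item If $\by\in G^n$ generates $J$, or is a generic tuple for $J$, then $J$ is $G$-cr if and only if the orbit of $\by$ is closed.
\item Complete reducibility passes to images and preimages under central isogenies, and to projections onto direct factors.
\item If $G$ is standard then $\Lie C_G(J)=\g^J$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i)--(iv) see \cite[Proposition 4.1]{Ser}, \cite[Lemma 2.12, Theorem 3.10, Corollaries 3.5, 3.7, 3.17]{BMR} and \cite[Theorem 5.8]{BMRT2}. Part (v) is clear for $GL_n$, and is \cite[Theorem 1.2]{BMRT1} in very good characteristic. It passes to direct products. It also passes along separable isogenies, which identify Lie algebras and map connected centralisers onto connected centralisers.
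\end{proof}

We need Luna's fundamental lemma, which holds in every characteristic.

\begin{lemma}[{\cite[Theorem 6.2]{BR}; see also \cite[\S3]{AHR}}]\label{lem:fundamental}
Let $R$ be reductive, let $\varphi\colon V\to V'$ be an $R$-morphism of smooth affine varieties, and let $v\in V$. Suppose that $\varphi$ is \'etale at $v$, that the orbits $Rv$ and $R\varphi(v)$ are closed, and that $\varphi$ restricts to an isomorphism between them. Then there is $f\in K[V]^R$ with $f(v)\ne0$ such that $V_f\to V'$ is strongly \'etale.
\end{lemma}

\subsection{Reduction to standard groups}

\begin{lemma}\label{lem:standard}
Suppose that $p$ is good for $G$. Then there are a connected reductive group $G_1$, a torus $S$, a standard group $G_2$, and bijective isogenies $G_1\to G$ and $G_1\times S\to G_2$.
\end{lemma}

\begin{proof}
Let $\tilde G$ be the direct product of $Z(G)^\circ$ and the simply connected covers of the simple factors of $G$. Let $Z$ be the finite group of $K$-points of the kernel of $\tilde G\to G$, and put $G_1=\tilde G/Z$. Form $\hat G$ from $\tilde G$ by replacing each factor $SL_n$, where $n=p^am$ with $a\ge1$ and $p\nmid m$, by
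\[ \{(g,t)\in GL_n\times K^* : \det g=t^m\}. \]
This group has a separable isogeny onto $GL_n$. It is the image of $SL_n\times K^*$ under the bijective isogeny $(g,z)\mapsto(zg,z^{p^a})$. Take $G_2=\hat G/Z$.
\end{proof}

A bijective isogeny is an isomorphism of abstract groups and a homeomorphism, and it matches up parabolic subgroups, Levi subgroups and unipotent radicals. Hence it suffices to prove Theorem \ref{thm:levi}(i),(ii) and Corollaries \ref{cor:jordan} and \ref{cor:reductive} for standard groups.

\subsection{A substitute for the logarithm}

The following map goes back to \cite[\S9]{BR}.

\begin{lemma}\label{lem:logexists}
If $G$ is standard, there is a $G$-equivariant morphism $\ell\colon G\to\g$ with $\ell(1)=0$ whose differential at $1$ is the identity.
\end{lemma}

\begin{proof}
For $GL_n$ take $\ell(g)=g-1$. A simple group in very good characteristic is separably isogenous to one with a representation $V$ for which $\g$ is a direct summand of $\mathfrak{gl}(V)$ \cite[I.5.3]{SS}; for the latter group, project $g-1$ to $\g$. Such maps pass to direct products, and pull back along separable isogenies. To push $\ell$ forward to $G/Z$, with $Z$ finite and central, choose a regular class function $f$ with $f(1)=1$ and $f(z)=0$ for $1\ne z\in Z$, and use $g\mapsto\sum_{z\in Z}f(zg)^2\ell(zg)$.
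\end{proof}

Whenever $G$ is standard we fix such a map $\ell$. It is \'etale at $1$, so in the completed local ring of $G\times G$ at $(1,1)$ there is a unique expansion
\begin{equation}\label{eq:law}
\ell(gg')=\ell(g)+\ell(g')+\sum_{m\ge2}\mu_m(\ell(g),\ell(g')),
\end{equation}
where $\mu_m\colon\g\times\g\to\g$ is homogeneous polynomial of degree $m$. By uniqueness, $\mu_m$ is $G$-equivariant and vanishes when either argument is zero.

\begin{lemma}\label{lem:log}
Let $G$ be standard and let $\lambda$ be a cocharacter of $G$.
\begin{enumerate}
\item For $j\ge1$, the map $\ell$ restricts to an isomorphism of varieties $Q_\lambda(j)\to\g({\ge}j)$.
\item The map $\ell$ is injective on the set of unipotent elements of $G$.
\item For $g,g'\in Q_\lambda$ the sum in \eqref{eq:law} is finite and the identity holds. If $u\in Q_\lambda$ and $z\in Q_\lambda(j)$, then $\ell(uz)\equiv\ell(zu)\equiv\ell(u)+\ell(z)$ modulo $\g({\ge}j+1)$.
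\item For every subgroup $H$ of $G$, the group $C_G(H)\cap Q_\lambda$ is connected, and $|C_G(H):C_G(H)^\circ|$ is prime to $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ and $\lambda'$ be cocharacters of a maximal torus $T$. Let $\Psi$ be the set of roots with $\langle\alpha,\lambda\rangle\ge j$ and $\langle\alpha,\lambda'\rangle\ge1$, and write the elements of the corresponding unipotent group as products of root elements $u=\prod_{\alpha\in\Psi}x_\alpha(t_\alpha)$. By $T$-equivariance, the component of $\ell(u)$ of weight $\beta$ involves only non-constant monomials $\prod t_\alpha^{n_\alpha}$ with $\sum n_\alpha\alpha=\beta$. It is therefore zero unless $\beta\in\Psi$. For $\beta\in\Psi$, it is $t_\beta$ plus a polynomial in coordinates of smaller $\lambda$-weight. So $\ell$ maps this group isomorphically onto its Lie algebra. Taking $\lambda'=\lambda$ gives (i).

Any two Borel subgroups share a maximal torus. So two unipotent elements $u,u'$ lie in groups $Q_\lambda,Q_{\lambda'}$ with $\lambda,\lambda'$ as above. If $\ell(u)=\ell(u')$, then by the case $j=1$ this vector is the image of an element of $Q_\lambda\cap Q_{\lambda'}$, and (i) gives $u=u'$. This proves (ii).

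By equivariance $\mu_m$ maps $\g({\ge}1)\times\g({\ge}1)$ into $\g({\ge}m)$, which is zero for large $m$. The two sides of \eqref{eq:law} are then regular functions on the irreducible variety $Q_\lambda\times Q_\lambda$ with the same expansion at $(1,1)$, so they agree. Every monomial in $\mu_m$ involves both arguments, which gives the congruences in (iii).

If $u\in C_G(H)\cap Q_\lambda$, then the curve $t\mapsto\ell^{-1}(t\ell(u))$ in $Q_\lambda$ joins $1$ to $u$, and $H$ centralises it by (ii). So $C_G(H)\cap Q_\lambda$ is connected. Hence every unipotent element of $C_G(H)$ lies in $C_G(H)^\circ$. An element of order $p$ in the component group would lift to a unipotent element, so there is none.
\end{proof}

\subsection{Modules for commuting subgroups}

Call a finite-dimensional module for a group $A\times B$ \emph{factorised} if it is a direct sum of modules $U\otimes W$, with $U$ an $A$-module and $W$ a $B$-module. Duals and tensor products of factorised modules are factorised.

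\begin{lemma}\label{lem:factorised}
Let $V$ be a finite-dimensional module for $A\times B$.
\begin{enumerate}
\item If $A$ or $B$ acts semisimply on $V$, then $V$ is factorised. If both do, then $V$ is semisimple.
\item If $V$ is a direct summand of a factorised module, then $V$ is factorised.
\item Let $B_0\le B$ have finite index prime to $p$. If $V$ is factorised for $A\times B_0$, then it is factorised for $A\times B$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $A$ acts semisimply then $V=\bigoplus U\otimes\Hom_A(U,V)$, summed over the irreducible $A$-modules $U$. This gives (i). If $U$ and $W$ are indecomposable, then $\End_{A\times B}(U\otimes W)=\End_A(U)\otimes\End_B(W)$ is local, because $K$ is algebraically closed. So (ii) follows from the Krull--Schmidt theorem. In (iii), $V$ is a summand of the module induced from its restriction to $A\times B_0$, and this induced module is factorised.
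\end{proof}

For a simple group $Y$ with highest short root $\alpha_0$, and a $Y$-module $V$, let $a(V)$ be the largest value of $\langle\beta,\alpha_0^\vee\rangle$ on the weights $\beta$ of $V$.

\begin{lemma}\label{lem:alcove}
Let $p\ge5$. The $Y$-module $V$ is semisimple if $a(V)+h_Y-1\le p$, if $Y=G_2$ and $a(V)\le3$, or if $Y=B_3$ and $a(V)\le2$.
\end{lemma}

\begin{proof}
By \cite[II.2.14]{Jan}, it suffices that the Weyl module of each composition factor be irreducible. In the first case the highest weights lie in the closure of the bottom alcove, and this is \cite[II.5.6]{Jan}. In the other cases the possible non-zero highest weights are $10$, $01$ for $G_2$ and $100$, $010$, $001$, $002$ for $B_3$. These Weyl modules are irreducible by \cite{Lub}.
\end{proof}

The last result we quote comes from Seitz's theory of good $A_1$ subgroups \cite{Sei}.

\begin{lemma}[{\cite[Proposition 53]{McN}; see also \cite{BBMR}}]\label{lem:goodA1}
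Let $G$ be simple with $p$ very good. Let $\varphi\colon SL_2\to G$ be a homomorphism such that every weight of $SL_2$ on $\g$ is at most $2p-2$. Then the restriction of $\varphi$ to the diagonal torus is a cocharacter associated to the nilpotent element $d\varphi\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$.
\end{lemma}

If $h$ is associated to $e$, then $h$ has the weighted Dynkin diagram of the class of $e$, and $C_G(e,h)=C_G(e)\cap C_G(h)$ is the reductive part of $C_G(e)$ \cite{Pre}. In good characteristic, the diagrams and the types of the groups $C_G(e,h)^\circ$ are those of characteristic zero. They are listed in \cite[\S13.1]{Car} and \cite[\S22.1]{LS}.

\section{Proof of Theorem \ref{thm:tensor}: the adjoint module}\label{sec:tensor}

Until Section \ref{sec:conclusion}, $G$ is simple of exceptional type and $p$ is good. Thus $p\ge5$, with $p\ge7$ for $E_8$, and every coefficient of the highest root is at most $p-1$.

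Call a subgroup $Y$ \emph{admissible} if it is a simple factor of $C_G(J)^\circ$ for some $G$-cr subgroup $J$. By Lemma \ref{lem:gcr}(i), admissible subgroups are $G$-cr. The main step is the following.

\begin{proposition}\label{prop:pair}
Let $Y_1$ and $Y_2$ be commuting admissible subgroups, neither of which acts semisimply on $\g$. Then $G=E_7$ and $p=5$, each of $Y_1$ and $Y_2$ is the connected centraliser of the other, and $\g$ is factorised for $Y_1\times Y_2$.
\end{proposition}

\subsection{Weights of admissible subgroups}

\begin{lemma}\label{lem:weights}
Let $Y$ be admissible.
\begin{enumerate}
\item If $\rank Y\ge2$, then no non-zero weight of $Y$ on $\g$ is divisible by $p$ in the weight lattice.
\item If $\rank Y=1$, then every weight of $Y$ on $\g$ is at most $2p-2$.
\item Suppose that $\rank Y=1$ and that $Y$ is not semisimple on $\g$. Then $Y$ lies in an exceptional simple factor $G_0$ of a Levi subgroup of $G$. For a suitable base of $G_0$, a coroot of $Y$ has value $2$ on one simple root $\gamma$ and value $0$ on the others. The coefficient $n$ of $\gamma$ in the highest root of $G_0$ satisfies $2n\ge p$.
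\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a simple factor of $R=C_G(J)^\circ$. Let $S$ be a maximal torus of $R$ and put $L=C_G(S)$. As $J\le L$, the torus $Z(L)^\circ$ lies in $R$, and so $S=Z(L)^\circ$.

Let $\alpha$ be a root of $R$ with respect to $S$. The Levi subgroup $L_\alpha=C_G((\ker\alpha)^\circ)$ contains the root subgroups of $R$ for $\pm\alpha$. It therefore properly contains $L$, and its semisimple rank exceeds that of $L$ by one. Choose a base $\Pi$ of $G$ for which $L$ and $L_\alpha$ are standard Levi subgroups, with bases $I$ and $I\cup\{\gamma\}$. The restrictions to $S$ of the roots in $\Pi\setminus I$ are linearly independent. Since $\alpha$ is a weight of $S$ on $\Lie L_\alpha$, we have $\alpha=m\gamma|_S$ for an integer $m$. Replacing $\Pi$ by $-\Pi$ if necessary, $m>0$. Then $m\langle\gamma,\alpha^\vee\rangle=2$.

Let $\beta$ be a weight of $S$ on $\g$. Its coordinates with respect to $\Pi\setminus I$ all have the same sign, and absolute value at most $p-1$. Suppose that $\beta\notin\mathbb Q\alpha$. Then $\beta$ and the weight $\beta-\langle\beta,\alpha^\vee\rangle\alpha$ share a non-zero coordinate, so their $\gamma$-coordinates both lie in $[0,p-1]$ or both lie in $[1-p,0]$. Hence
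\begin{equation}\label{eq:string}
|\langle\beta,\alpha^\vee\rangle|\le p-1\qquad\text{whenever }\beta\notin\mathbb Q\alpha.
\end{equation}
If $\rank Y\ge2$, a weight which is non-zero on $S\cap Y$ pairs non-trivially with two non-proportional coroots of $Y$. The bound \eqref{eq:string} applies to at least one of them, and (i) follows.

Now let $Y$ have roots $\pm\alpha$. Let $G_0$ be the simple factor of $L_\alpha$ having $\gamma$ as a root, and define $n$ as in (iii), so that $n\le p-1$. The root subgroups of $Y$ lie in $L_\alpha\cap Q_{\pm\alpha^\vee}\le G_0$, so $Y\le G_0$. If $\beta\in\mathbb Q\alpha$ then $\beta=t\gamma|_S$ with $|t|\le n$, and $|\langle\beta,\alpha^\vee\rangle|\le 2n/m$. With \eqref{eq:string} this gives (ii). In (iii), some weight is at least $p$ by Lemma \ref{lem:alcove}. This forces $m=1$ and $2n\ge p$. In particular $n\ge3$, so $G_0$ is exceptional.
\end{proof}

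\subsection{Subgroups of rank one}

Here we prove Proposition \ref{prop:pair} when one of the two subgroups, say $Y_1$, has rank one.

Let $Y$ be as in Lemma \ref{lem:weights}(iii), with coroot $h$ and positive root vector $e$. By Lemma \ref{lem:goodA1}, $h$ is associated to $e$, both in $G_0$ and in $G$. The weighted Dynkin diagrams whose only non-zero label is a $2$ on a node with $n\ge3$ are:
\begin{itemize}
\item with $n=3$: $F_4(a_3)$ in $F_4$; $D_4(a_1)$ in $E_6$, $E_7$, $E_8$; $A_3+A_2+A_1$ in $E_7$; $D_4(a_1)+A_2$ in $E_8$;
\item with $n=4$: $A_4+A_2$ in $E_7$, $E_8$;
\item with $n=5$: $E_8(a_7)$ in $E_8$.
\end{itemize}
Since $2n\ge p$, the possibilities for $G$, $p$ and $e$ are those in Table \ref{tab:rank1}.

\begin{table}[htbp]
\centering
\caption{Possible admissible subgroups of rank one which are not semisimple on $\g$}\label{tab:rank1}
\vspace{6pt}
\begin{tabular}{lllll}
\hline
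$G$ & $p$ & Class of $e$ & $C_G(h)'$ & $C_G(e,h)^\circ$\\ \hline
$F_4$ & $5$ & $F_4(a_3)$ & $A_1\tilde A_2$ & $1$\\
$E_6$ & $5$ & $D_4(a_1)$ & $A_1A_2^2$ & a torus\\
$E_7$ & $5$ & $D_4(a_1)$ & $A_1A_5$ & $A_1^3$\\
$E_7$ & $5$ & $A_3+A_2+A_1$ & $A_2A_4$ & $A_1$\\
$E_7$ & $5,7$ & $A_4+A_2$ & $A_1A_2A_3$ & $A_1$\\
$E_8$ & $7$ & $A_4+A_2$ & $A_2D_5$ & $A_1^2$\\
$E_8$ & $7$ & $E_8(a_7)$ & $A_3A_4$ & $1$\\ \hline
\end{tabular}
\end{table}

Write $e_1,h_1$ for the data attached to $Y_1$. Since $Y_2\le C_G(e_1,h_1)^\circ$, the table shows that $G=E_7$ or $E_8$ and that $Y_2$ has rank one. So the data $e_2,h_2$ of $Y_2$ also appear in the table.

We use the following observation twice. Suppose that $Y_2$ lies in a subsystem subgroup with a factor of type $A$, and has highest weight $b$ on the natural module for that factor. Then $2b$ is a weight on $\g$, so $b\le p-1$ by Lemma \ref{lem:weights}(ii). Thus the natural module is a direct sum of restricted irreducible modules.

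Let $G=E_8$. Then $e_1$ and $e_2$ both lie in the class $A_4+A_2$. The pair $(e_1,h_1)$ comes from a Levi subgroup of type $E_7$. By Table \ref{tab:rank1} and dimension, $C_G(e_1,h_1)^\circ$ is the product of $C_G(E_7)^\circ=A_1$ and $C_{E_7}(e_1,h_1)^\circ$. Hence $Y_2$ lies in a subsystem subgroup $A_1^2A_2A_3$. Normalise the coroots of $G$ to have square length $2$. The cocharacters associated to regular elements of $A_1$, $A_2$, $A_3$, $A_4$ have square lengths $2$, $8$, $20$, $40$. By the observation, $h_2$ has square length at most $2+2+8+20=32$. But the class $A_4+A_2$ requires $40+8=48$, a contradiction.

Now let $G=E_7$. All factors of $C_G(h_1)'$ have type $A$, so $e_2$ is regular in a Levi subalgebra of $\Lie C_G(h_1)$. Thus $e_2$ is not in the class $D_4(a_1)$, and by symmetry neither is $e_1$. The two remaining labels have rank $6$, so $e_2$ is regular in $\Lie C_G(h_1)$. It follows that $p=5$, and we may take $e_1$ in the class $A_4+A_2$ and $e_2$ in the class $A_3+A_2+A_1$. By the last column of the table, each $Y_i$ is the connected centraliser of the other.

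By the observation, $Y_2$ acts on the natural modules of $C_G(h_1)'=A_1A_2A_3$ as $V(1)$, $V(2)$ and $V(3)$. Its characters on the weight spaces of $h_1$ are therefore
\begin{align*}
\g(8)&:\ \chi_2,\\
\g(6)&:\ \chi_1\chi_3=\chi_4+\chi_2,\\
\g(4)&:\ \chi_2(\chi_4+\chi_0)=\chi_6+\chi_4+2\chi_2,\\
\g(2)&:\ \chi_1\chi_2\chi_3=\chi_6+2\chi_4+2\chi_2+\chi_0,\\
\g(0)&:\ \chi_6+2\chi_4+3\chi_2+\chi_0.
\end{align*}
Taking successive differences, the character of $Y_1\times Y_2$ on $\g$ is
\[ (\chi_8+\chi_0)\otimes\chi_2\ +\ (\chi_6+\chi_2)\otimes\chi_4\ +\ \chi_4\otimes(\chi_6+\chi_2)\ +\ \chi_2\otimes\chi_0. \]
For $p=5$ the linkage classes of even weights up to $8$ are $\{0,8\}$, $\{2,6\}$ and $\{4\}$. By the linkage principle, $\g$ is a direct sum of four submodules with the four characters displayed. On each of them one of $Y_1$, $Y_2$ has all its weights at most $4$, and so acts semisimply. By Lemma \ref{lem:factorised}(i), $\g$ is factorised.

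\subsection{Subgroups of rank at least two}

To finish the proof of Proposition \ref{prop:pair}, we suppose that $2\le\rank Y_1\le\rank Y_2$ and derive a contradiction. Let $Z$ be a maximal torus of the reductive group $R=C_G(Y_1)^\circ$, and put $L=C_G(Z)$. Then $Y_1$ is $L$-irreducible by Lemma \ref{lem:gcr}(ii), and $Z=Z(L)^\circ$. Since $Y_2\le R$,
\begin{equation}\label{eq:rank}
\rank Y_1\le\rank L'\le\rank G-\rank Y_1.
\end{equation}
So $G\ne G_2$. If $G=F_4$ then $Y_1=L'$ has type $A_2$ or $B_2$, and its coroots are coroots of $G$. Then $a(\g)\le2$, and $Y_1$ is semisimple on $\g$ by Lemma \ref{lem:alcove}, a contradiction. Hence $G$ has type $E$.

Let $L_0$ be a classical simple factor of $L'$, with natural module $V$. By \eqref{eq:rank}, $L_0$ has rank at most $6$. The simply connected cover of $Y_1$ acts irreducibly on $V$ if $L_0$ has type $A$. If $L_0$ has type $D$, then $V$ is an orthogonal sum of pairwise non-isomorphic non-degenerate irreducible submodules \cite[Lemma 2.2]{LTe}.

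We claim that these irreducible modules are restricted. If one of them were a Frobenius twist of a non-trivial module, it would have weights $p\nu$ and $p\nu'$ with $\nu\ne\pm\nu'$. Then $p(\nu-\nu')$ would be a weight on $\Lie L_0$, contrary to Lemma \ref{lem:weights}(i). By Steinberg's tensor product theorem, the only other non-restricted irreducible modules of dimension at most $12$ are $9$-dimensional modules for $A_2$. These are too large for type $A$, and they are not self-dual. This proves the claim.

From \eqref{eq:rank} and the dimensions of small restricted modules \cite{Lub}, the possibilities are those of Table \ref{tab:rank2}, up to graph automorphisms of $L_0$. Here $\alpha_0$ is the highest short root of $Y_1$. The last two columns, which are read off from the fourth, give the largest values of $\alpha_0^\vee$ on the roots of $L_0$ and on the weights of its minuscule modules.

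\begin{table}[htbp]
\centering
\caption{Projections of $Y_1$ to the classical factors of $L'$}\label{tab:rank2}
\vspace{6pt}
\begin{tabular}{llllcc}
\hline
$Y_1$ & $L_0$ & $V$ & Positive weights of $\alpha_0^\vee$ on $V$ & Roots & Minuscule\\ \hline
$A_2$ & $A_2$ & $10$ & $1$ & $2$ & $1$\\
 & $D_4$ & $11$ & $2,1,1$ & $3$ & $2$\\
 & $A_5$ & $20$ & $2,1$ & $4$ & $3$\\
$B_2$ & $A_3$ & $01$ & $1,1$ & $2$ & $2$\\
 & $A_4$ & $10$ & $2$ & $4$ & $2$\\
 & $D_5$ & $02$ & $2,2,2$ & $4$ & $3$\\
$G_2$ & $D_4$ & $10+00$ & $2,1,1$ & $3$ & $2$\\
 & $A_6$ & $10$ & $2,1,1$ & $4$ & $4$\\
$A_3$ & $A_3$ & $100$ & $1$ & $2$ & $1$\\
 & $A_5$ & $010$ & $1,1$ & $2$ & $2$\\
$B_3$ & $D_4$ & $100+000$ & $2$ & $2$ & $2$\\
$C_3$ & $A_5$ & $100$ & $1,1$ & $2$ & $2$\\
$A_4$ & $A_4$ & $1000$ & $1$ & $2$ & $1$\\
$D_4$ & $D_4$ & $1000$ & $1,1$ & $2$ & $1$\\ \hline
\end{tabular}
\end{table}

As $G$ is simply laced, a root of $G$ outside $L$ restricts to each factor of $L'$ as zero or as a weight of a minuscule module. So if $L'=L_0$, then $a(\g)$ is at most the entry in the fifth column. If $L'$ is not simple then, as $A_2^3$ is not of Levi type, $(Y_1,L')$ is $(A_2,A_2^2)$, $(A_2,A_2D_4)$ or $(B_2,A_3^2)$. In these cases $a(\g)$ is at most $2$, $3$ or $4$ respectively. Since $Y_1$ is not semisimple on $\g$, Lemma \ref{lem:alcove} and \eqref{eq:rank} leave only the following pairs $(G,L')$:
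\[ (E_6,A_4),\quad (E_7,A_4),\quad (E_7,A_5),\quad (E_7,D_5),\quad (E_8,A_6),\quad (E_8,E_6). \]
We show that in each of these cases $Y_2$ is semisimple on $\g$.

Fix a maximal torus $T$ of $L$. Let $R_0$ be the subsystem subgroup given by the roots orthogonal to all roots of $L$. It centralises $L'$, so $R_0\le R$, and its coroots are cocharacters of $Z$. In each listed case $R_0$ has type $A_1$ or $A_2$. Moreover $\rank R=2$, except for $(E_7,A_4)$, where $\rank R=3$ and $R_0=A_2$. So $R$ has a unique simple factor $R_1$ of rank at least two, and $R_1$ contains both $Y_2$ and $R_0$.

Each element of $N_G(Z)$ normalises $L$, and acts on $Z$ as some element of $N_G(T)\cap N_G(L)$ does. It therefore stabilises the span of the coroots of $R_0$. The Weyl group of $R_1$ acts irreducibly on the span of the coroots of $R_1$, so $\rank R_0=\rank R_1$. Thus $R_0=A_2$, and the maximal tori of $Y_2$ and $R_0$ are conjugate.

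The non-zero weights of $R_0$ on $\g$ are its six roots and the six weights of its two minuscule modules. These form a root system of type $G_2$, which contains the roots of $Y_2$ and is preserved by their reflections. Hence $Y_2$ has type $A_2$ or $G_2$, with $a(\g)\le3$. By Lemma \ref{lem:alcove} it is semisimple on $\g$. This contradiction completes the proof of Proposition \ref{prop:pair}. \qed

\subsection{Completion of the proof}\label{sec:conclusion}

Let $G$ be standard, let $J$ be $G$-cr, and put $D=C_G(J)$. We may assume that $J$ is closed. By Lemmas \ref{lem:log}(iv) and \ref{lem:factorised}(iii), it suffices to show that $\g$ is factorised for $J\times D^\circ$. By Lemma \ref{lem:gcr}(iv), the truth of this statement for all $J$ is unaffected by separable isogenies, and passes to direct products. So we may assume that $G$ is $GL(V)$, or one of $SL(V)$, $Sp(V)$, $SO(V)$ in very good characteristic, or exceptional.

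In the classical cases $J$ acts semisimply on $V$ \cite[3.2.2]{Ser}, so $V$ is factorised. As $\g$ is a summand of $V\otimes V^*$, Lemma \ref{lem:factorised}(ii) applies.

Let $G$ be exceptional. Put $A=D^\circ$ and $B=C_G(A)$, so that $J\le B$. The groups $A$ and $B$ are $G$-cr, and the simple factors of $A$ and of $B^\circ$ are admissible. If $A$ or $B^\circ$ acts semisimply, then $\g$ is factorised for $A\times B^\circ$. Otherwise, by Lemma \ref{lem:factorised}(i), there are simple factors $Y_1$ of $A$ and $Y_2$ of $B^\circ$ which do not act semisimply. Proposition \ref{prop:pair} then gives $A=Y_1$ and $B^\circ=Y_2$, and again $\g$ is factorised for $A\times B^\circ$. By Lemmas \ref{lem:log}(iv) and \ref{lem:factorised}(iii), it is factorised for $A\times B$, and hence for $A\times J$. \qed

\section{Proof of Theorem \ref{thm:slice}: \'etale slices}\label{sec:slice}

\subsection{Construction of the slice}\label{sec:construct}

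Let $G$ be standard and let $\by=(y_1,\ldots,y_n)$ have closed orbit. The closed subgroup $J$ generated by the $y_r$ is $G$-cr, and $D=C_G(J)$ is reductive. Identify the tangent space to $G^n$ at $\by$ with $\g^n$ by right translation. The differential of the orbit map is then
\[ \delta\colon\g\to\g^n,\qquad \delta(b)=(b-y_1b,\ldots,b-y_nb). \]
Its kernel is $\g^J=\Lie D$. So $G/D$ maps isomorphically onto the orbit, whose tangent space is $\delta(\g)$.

Write $\g=\bigoplus U_i\otimes W_i$ as in Theorem \ref{thm:tensor}. Then $\delta=\bigoplus\delta_i\otimes1$, where $\delta_i\colon U_i\to U_i^n$ is given by the same formula. If $N_i$ is any vector space complement to $\delta_i(U_i)$ in $U_i^n$, then
\begin{equation}\label{eq:normal}
N=\bigoplus_i N_i\otimes W_i
\end{equation}
is a $D$-stable complement to $\delta(\g)$. We identify it with the normal space.

Define $\psi\colon G^n\to\g^n$ by $\psi(g_1y_1,\ldots,g_ny_n)=(\ell(g_1),\ldots,\ell(g_n))$. This map is $D$-equivariant, and \'etale at $\by$. The set where it is not \'etale is closed and $D$-stable, and misses the $D$-fixed point $\by$. So some $f\in K[G^n]^D$ vanishes on this set and has $f(\by)\ne0$. Put $\Sigma'=\psi^{-1}(N)_f$. This is a smooth affine $D$-variety, \'etale over $N$, with tangent space $N$ at $\by$.

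The map of smooth affine varieties $G\times^D\Sigma'\to G^n$ has bijective differential at $[1,\by]$, so it is \'etale there. It maps the closed orbit $G/D$ of this point isomorphically onto the orbit of $\by$. Apply Lemma \ref{lem:fundamental} to this map and to the $D$-morphism $\Sigma'\to N$. As $K[G\times^D\Sigma']^G=K[\Sigma']^D$, we obtain two invariants $f_1,f_2\in K[\Sigma']^D$. Then $\Sigma=\Sigma'_{f_1f_2}$ has the required properties.

We record the consequence which is used in Section \ref{sec:linear}.

\begin{lemma}\label{lem:fusion}
Let $\Sigma_0=\{\bz\in G^n : \psi(\bz)\in N\text{ and }\by\in\overline{D\bz}\}$. If $g\in G$, and both $\bz$ and $g\bz$ lie in $\Sigma_0$, then $g\in D$.
\end{lemma}

\begin{proof}
The slice $\Sigma$ is a $D$-stable open neighbourhood of $\by$ in $\psi^{-1}(N)$, so it contains $\Sigma_0$. All points of $\Sigma_0$ have the same image in $\Sigma\git D$. Thus the points $[g,\bz]$ and $[1,g\bz]$ of $G\times^D\Sigma$ have the same images in $\Sigma\git D$ and in $G^n$. Since the map is strongly \'etale, they are equal.
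\end{proof}

\subsection{Necessity of the hypothesis}

Let $G$ be simple, with $p$ not very good. If $G\times^D\Sigma\to G^n$ is \'etale, then $G/D\to G^n$ is injective on tangent spaces, and so $\Lie D=\ker\delta$. Using generic tuples, it therefore suffices to find a $G$-irreducible subgroup $J$ with finite centraliser and $\g^J\ne0$.

If $p$ is bad, some simple root has coefficient $p$ in the highest root. Deleting it from the extended Dynkin diagram gives a semisimple subgroup $J$ containing a maximal torus $T$. The roots of $J$ span a sublattice of index divisible by $p$ in the character group of $T$. So their differentials all vanish on some non-zero element of $\Lie T$, and $J$ fixes this element.

Otherwise $G$ has type $A_{m-1}$ with $p\mid m$. If $\g^G\ne0$, take $J=G$. If not, then $\g=\mathfrak{pgl}_m$. The subgroup $J$ generated by the diagonal torus and a lift of an $m$-cycle then fixes the image of $\operatorname{diag}(1,2,\ldots,m)$. \qed

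\section{Proof of Theorem \ref{thm:linear}: linearisation}\label{sec:linear}

Let $G$, $X$, $\rho_0$ and $D$ be as in the theorem, and let $X$ act on $G$ and $\g$ through $\rho_0$. Choose $x_1,\ldots,x_n\in X$ such that $\by=(\rho_0(x_1),\ldots,\rho_0(x_n))$ is a generic tuple for $\rho_0(X)$. It has closed orbit and stabiliser $D$. By Theorem \ref{thm:tensor}, $\g=\bigoplus U_i\otimes W_i$ as a module for $X\times D$. Use this decomposition to choose $N$ as in \eqref{eq:normal}.

\subsection{Splitting the cochain complex}

Let $C^r=C^r(X,\g)$ be the space of $r$-cochains, with cocycles $Z^r$ and coboundaries $B^r$. On $C^1$ the differential is $dc(x,x')=c(x)+xc(x')-c(xx')$. As a complex of $D$-modules,
\[ C^\bullet=\bigoplus_i C^\bullet(X,U_i)\otimes W_i. \]
Since $X$ and $\by$ have the same fixed points on $\g$, evaluation at $x_1,\ldots,x_n$ maps $B^1$ isomorphically onto $\delta(\g)$. So the cochains whose evaluation lies in $N$ form a complement to $B^1$. We choose further vector space complements in each $C^r(X,U_i)$ and tensor them with $W_i$. This gives $D$-stable decompositions
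\[ C^r=B^r\oplus\cH^r\oplus E^r,\qquad Z^r=B^r\oplus\cH^r\qquad(r=1,2), \]
such that
\begin{equation}\label{eq:gauge}
\cH^1\oplus E^1=\{c\in C^1 : (c(x_1),\ldots,c(x_n))\in N\}.
\end{equation}
We identify $\cH^r$ with $H^r(X,\g)$. The map $d\colon E^1\to B^2$ is an isomorphism. Let $s\colon C^2\to E^1$ be the $D$-homomorphism which inverts it on $B^2$ and vanishes on $\cH^2\oplus E^2$.

A cocharacter $\lambda$ of $D$ grades each $C^r$, with $C^r(j)=C^r(X,\g(j))$. All the subspaces and maps above respect this grading. The nullcone $\cN$ is the union of the spaces $\cH^1\cap C^1({\ge}1)$ as $\lambda$ varies.

Write a map $\rho\colon X\to G$ as $\rho(x)=\phi(x)\rho_0(x)$. Call $\rho$ a \emph{$\lambda$-map} if $\phi(X)\subseteq Q_\lambda$, and in this case put $c_\rho=\ell\circ\phi$. By Lemma \ref{lem:log}(i), $\rho\mapsto c_\rho$ is a bijection from the $\lambda$-maps to $C^1({\ge}1)$. By Lemma \ref{lem:log}(ii), $c_\rho$ determines $\rho$ even when $\lambda$ is not specified. Call a homomorphism $\rho$ \emph{normalised} if it is a $\lambda$-map for some cocharacter $\lambda$ of $D$, and $c_\rho\in\cH^1\oplus E^1$.

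\begin{lemma}\label{lem:gauge}
Let $\lambda$ be a cocharacter of $D$. Every homomorphism which is a $\lambda$-map is $Q_\lambda$-conjugate to a normalised homomorphism.
\end{lemma}

\begin{proof}
Let $b\in\g(j)$ with $j\ge1$, and let $z\in Q_\lambda(j)$ satisfy $\ell(z)=b$. Conjugation by $z$ replaces $\phi(x)$ by $z\,\phi(x)\,({}^xz)^{-1}$. By Lemma \ref{lem:log}(iii), this adds the coboundary $x\mapsto b-xb$ to $c_\rho$, modulo $C^1({\ge}j+1)$. We can therefore remove the $B^1$-component of $c_\rho$ in weights $1,2,\ldots$ successively.
\end{proof}

\subsection{The obstruction map}

For $c\in C^1$ consider the formal sum
\[ q(c)(x,x')=\sum_{m\ge2}\mu_m\bigl(c(x),xc(x')\bigr). \]
Its terms are $D$-equivariant homogeneous polynomial maps $C^1\to C^2$ of degree at least two. On $C^1({\ge}1)$ the sum is finite, and by Lemma \ref{lem:log}(iii) every $\lambda$-map $\rho$ satisfies
\begin{equation}\label{eq:defect}
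(dc_\rho+q(c_\rho))(x,x')=\ell\bigl(\phi(x)\,{}^x\phi(x')\bigr)-\ell\bigl(\phi(xx')\bigr).
\end{equation}
So $\rho$ is a homomorphism if and only if $dc_\rho+q(c_\rho)=0$.

For $v\in\cH^1$ consider the equation
\begin{equation}\label{eq:kuranishi}
c=v-s\,q(c).
\end{equation}
Solving degree by degree gives a unique formal solution $F(v)=v+F_2(v)+F_3(v)+\cdots$, where $F_m\colon\cH^1\to E^1$ is $D$-equivariant and homogeneous polynomial of degree $m$. Let $\omega_m(v)$ be the $\cH^2$-component of the term of degree $m$ in $q(F(v))$.

If $v\in\cH^1\cap C^1({\ge}1)$, then by equivariance $F_m(v)$ and $\omega_m(v)$ involve only $\lambda$-weights which are at least $m$. Up to $D$-conjugacy, only finitely many subspaces $\g({\ge}1)$ arise from cocharacters of $D$. So there is an $m_0$ such that $F_m$ and $\omega_m$ vanish on $\cN$ for all $m>m_0$. Put
\[ \omega=\omega_2+\cdots+\omega_{m_0}. \]

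For $v\in\cH^1\cap C^1({\ge}1)$, the finite sum $F(v)$ is a solution of \eqref{eq:kuranishi} in $C^1({\ge}1)$, and $\omega(v)$ is the $\cH^2$-component of $q(F(v))$. It is the only solution in $C^1({\ge}1)$, because for $c$ in this space the weight $j$ part of $q(c)$ depends only on the parts of $c$ of weight less than $j$.

\begin{lemma}\label{lem:kuranishi}
The map sending $\rho$ to the $\cH^1$-component of $c_\rho$ is a $D$-equivariant bijection from the set of normalised homomorphisms to $\{v\in\cN:\omega(v)=0\}$.
\end{lemma}

\begin{proof}
Equivariance is clear. Let $\rho$ be normalised, and write $c=c_\rho=v+e$ with $v\in\cH^1$ and $e\in E^1$. Then $v\in\cH^1\cap C^1({\ge}1)$ for some $\lambda$. Applying $s$ to $dc+q(c)=0$ gives $e+sq(c)=0$. So $c$ solves \eqref{eq:kuranishi}, and $c=F(v)$. Thus $v$ determines $\rho$. Taking $\cH^2$-components in the same equation gives $\omega(v)=0$.

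Conversely, let $v\in\cH^1\cap C^1({\ge}1)$ with $\omega(v)=0$. Put $c=F(v)$, and let $\rho$ be the $\lambda$-map with $c_\rho=c$. We must show that $\rho$ is a homomorphism. Put $\epsilon=dc+q(c)$. Then $s\epsilon=(c-v)+sq(c)=0$, and the $\cH^2$-component of $\epsilon$ is $\omega(v)=0$. So $\epsilon\in E^2$.

Define $z\colon X\times X\to Q_\lambda$ by $\rho(x)\rho(x')=z(x,x')\rho(xx')$. Suppose that $z$ takes values in $Q_\lambda(j)$. By \eqref{eq:defect} and Lemma \ref{lem:log}(iii), the weight $j$ part $\epsilon_j$ of $\epsilon$ equals that of $\ell\circ z$. Associativity gives
\[ z(x,x')\,z(xx',x'')=\rho(x)z(x',x'')\rho(x)^{-1}\,z(x,x'x''). \]
Read this identity in $Q_\lambda(j)/Q_\lambda(j+1)$. The map $\ell$ identifies this group with $\g(j)$, and $Q_\lambda$ acts trivially on it. So the identity says that $\epsilon_j$ is a $2$-cocycle. As $\epsilon_j\in E^2$, it is zero, and $z$ takes values in $Q_\lambda(j+1)$. By induction $z=1$.
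\end{proof}

\subsection{Conjugacy and centralisers}

Let $\rho_v$ be the normalised homomorphism corresponding to $v$ in Lemma \ref{lem:kuranishi}. It has semisimplification $\rho_0$, and $v=0$ gives $\rho_0$ itself. Conversely, suppose that a homomorphism has image in $P_\lambda$ and projects to $\rho_0$ in $L_\lambda$. Then $\lambda$ is a cocharacter of $D$ and the homomorphism is a $\lambda$-map. So Lemma \ref{lem:gauge} gives (i).

By \eqref{eq:gauge}, the tuple $\bz_v=(\rho_v(x_1),\ldots,\rho_v(x_n))$ satisfies $\psi(\bz_v)\in N$, and a cocharacter of $D$ contracts it to $\by$. Thus $\bz_v\in\Sigma_0$. If $g\rho_vg^{-1}=\rho_w$ then $g\bz_v=\bz_w$, so $g\in D$ by Lemma \ref{lem:fusion}. For $g\in D$ we have $g\rho_vg^{-1}=\rho_{gv}$ by Lemma \ref{lem:kuranishi}. This proves (ii).

Finally, suppose that the $\lambda$-map $\rho_v$ has $G$-cr image. This image lies in $uL_\lambda u^{-1}$ for some $u\in Q_\lambda$, and then $\rho_v=u\rho_0u^{-1}$. By (ii), $v=0$. \qed

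\section{Proof of Theorem \ref{thm:levi} and Corollaries \ref{cor:jordan}--\ref{cor:character}}\label{sec:corollaries}

By Lemma \ref{lem:standard}, we may assume that $G$ is standard whenever $p$ is good.

\begin{proof}[Proof of Corollary \ref{cor:jordan}]
Write $P=P_\lambda$. Let $\rho$ be the inclusion of $X$ in $G$ and let $\rho_0$ be its projection to $L_\lambda$. By minimality of $P$, the image of $\rho_0$ is $L_\lambda$-irreducible, hence $G$-cr. By Lemma \ref{lem:gauge}, there is $u\in Q_\lambda$ such that $u\rho u^{-1}$ is normalised. By Theorem \ref{thm:linear}(ii), $uC_G(X)u^{-1}$ centralises $\rho_0(X)$. So $C_G(X)$ centralises $u^{-1}\rho_0(X)u$, which is the projection of $X$ to $L=u^{-1}L_\lambda u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:levi}]
Apply Corollary \ref{cor:jordan} with $X=C$. We obtain a parabolic subgroup $P=QL$ containing $C$ such that the projection $M$ of $C$ to $L$ is $G$-cr and is centralised by $C_G(C)$. But $H\le C_G(C)$, so $M\le C_G(H)=C$. Hence $M=C\cap L$, and the decomposition $P=Q\rtimes L$ restricts to $C=(C\cap Q)\rtimes M$. The group $C\cap Q$ is connected by Lemma \ref{lem:log}(iv), and $M$ is reductive. So $C\cap Q=R_u(C)$, which proves (i).

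Let $\pi\colon C\to M$ be the projection, and let $J\le C$ be $G$-cr. As $J$ lies in a $Q$-conjugate of $L$, the group $\pi(J)$ is conjugate to $J$, and so is $G$-cr. By the Borel--Tits theorem \cite{BT}, there is a parabolic subgroup $P_1$ containing $N_G(R_u(C))$ whose unipotent radical $Q_1$ contains $R_u(C)$. It contains both $C$ and $H$. Each of $J$ and $\pi(J)$ lies in a Levi subgroup of $P_1$. These Levi subgroups are $Q_1$-conjugate, and $\pi(x)\in Q_1x$ for all $x\in J$. Therefore the set
\[ \Omega=\{u\in Q_1 : uxu^{-1}=\pi(x)\text{ for all }x\in J\} \]
is non-empty. It is a left coset of $C_{Q_1}(J)$, and it is stable under conjugation by $H$. We find an $H$-fixed point in it.

Put $D=C_G(J)$, so that $H\le D$. By Theorem \ref{thm:tensor}, $\g^J=\bigoplus U_i^J\otimes W_i$ has a $D$-stable complement $\mathfrak m$ in $\g$. Write $P_1=P_\lambda$ with $J\le L_\lambda$. Then $\lambda$ is a cocharacter of $D$, so $\g^J$ and $\mathfrak m$ are graded. Also $\ell$ maps $Q_\lambda(j)^J$ bijectively onto $\g({\ge}j)^J$.

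We claim that exactly one $u\in\Omega$ has $\ell(u)\in\mathfrak m$. For existence, start with any $u\in\Omega$ and multiply on the right by elements of $Q_\lambda(j)^J$ for $j=1,2,\ldots$ in turn. By Lemma \ref{lem:log}(iii), we can remove the $\g^J$-component of $\ell(u)$ one weight at a time. For uniqueness, suppose that $u$ and $uz$ both have the property, with $z\in Q_\lambda(j)^J\setminus Q_\lambda(j+1)$. Then the weight $j$ part of $\ell(uz)-\ell(u)$ is a non-zero element of $\g^J\cap\mathfrak m$, which is impossible.

As $H$ stabilises $\Omega$ and $\mathfrak m$, it centralises this element $u$. So $u$ lies in $C\cap Q_1$. This is a connected unipotent normal subgroup of $C$, by Lemma \ref{lem:log}(iv). Hence $u\in R_u(C)$ and $uJu^{-1}=\pi(J)\le M$, which proves (ii).

Now let $p$ be bad, and let $H$ be generated by a regular unipotent element $u$. Then $C$ lies in the unique Borel subgroup containing $u$, so any $G$-cr subgroup of $C$ lies in a torus. If (i) held, then $u$ would lie in $R_u(C)$. But $u\notin C^\circ$ by \cite[Theorem 4.12]{Spr}.
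\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:reductive}]
Part (i) follows from Theorem \ref{thm:levi}(i) and Lemma \ref{lem:gcr}(i). In (ii), $C_G(M)$ contains $H$ and is $G$-cr. Let $R$ be any reductive centraliser. By (i), $R$ is $G$-cr. So $J=C_G(R)$ is $G$-cr, and $R=C_G(J)$. If $H\le R$ then $J\le C_G(H)$, so $J$ is $C_G(H)$-conjugate into $M$. Taking centralisers gives (ii).

Using a generic tuple for $J$, we see that every reductive centraliser is the stabiliser of a point with closed orbit in $G^n$, for one fixed $n$. Let $\Xi$ be a non-empty closed subset of $G^n\git G$. Among the points with closed orbit lying over $\Xi$, choose one whose stabiliser $D$ has least dimension, and subject to this has fewest components. Let $\Sigma$ be a slice at this point. The image of $\Sigma\git D$ in $G^n\git G$ is open. Every point of $G^n$ lying over this image has the same stabiliser as some point of $G\times^D\Sigma$, so its stabiliser is conjugate into $D$. By minimality, all closed orbits over a non-empty open subset of $\Xi$ have stabiliser conjugate to $D$. Part (iii) follows by noetherian induction.
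\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:character}]
A choice of generators makes $\mathcal R=\Hom(\Gamma,G)$ a closed $G$-stable subscheme of $G^n$, in which $\rho_0$ has closed orbit. Let $\Sigma$ be the slice at $\rho_0$ given by Theorem \ref{thm:slice}, and put $\Sigma_\Gamma=\Sigma\cap\mathcal R$. Base change gives
\[ G\times^D\Sigma_\Gamma\cong(\Sigma\git D)\times_{G^n\git G}\mathcal R. \]
Invariants commute with flat base change, so $\Sigma_\Gamma\git D\cong(\Sigma\git D)\times_{G^n\git G}(\mathcal R\git G)$. This is \'etale over $\mathcal R\git G$, and the result follows.
\end{proof}

\section{Examples}\label{sec:examples}

We illustrate Theorem \ref{thm:linear} by recovering three classes from \cite[\S\S5.10, 6.1, 7.5]{LT}, together with their connected centralisers. In each case $\rho_0$ is the natural map onto a $G$-cr subgroup $X_0$. The cohomology groups that we need are recorded in \cite[\S3.3]{LT}. In this section, bold numerals denote dimensions of modules and $U_i$ denotes a unipotent group of dimension $i$.

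Let $p=7$, and let $X_0=G_2$ be maximal in $F_4<E_6$. The subgroups $F_4A_1<E_7$ and $F_4G_2<E_8$ act on $\g$ as
\[ (\mathbf{52},\mathbf1)+(\mathbf1,\mathbf3)+(\mathbf{26},\mathbf3)\qquad\text{and}\qquad(\mathbf{52},\mathbf1)+(\mathbf1,\mathbf{14})+(\mathbf{26},\mathbf7). \]
On restriction to $X_0$, the module $\mathbf{26}$ is $20$, and $\mathbf{52}$ has composition factors $01$ and $11$. Of these only $20$ has non-zero first cohomology, of dimension one. So $D^\circ=A_1$ with $H^1(X,\g)=\mathbf3$ in $E_7$, and $D^\circ=G_2$ with $H^1(X,\g)=\mathbf7$ in $E_8$.

Next let $G=E_7$ and $p=5$. The subgroup $A_1B_2B_3<A_1D_6$ acts on $\g$ as
\[ (\mathbf3,\mathbf1,\mathbf1)+(\mathbf1,\mathbf{10},\mathbf1)+(\mathbf1,\mathbf1,\mathbf{21})+(\mathbf1,\mathbf5,\mathbf7)+(\mathbf2,\mathbf4,\mathbf8). \]
Let $X_0<A_1B_2$ have type $A_1$, acting on $\mathbf2$ as the Frobenius twist $V(1)^{[1]}$ and on $\mathbf4$ as $V(3)$. The only composition factor of $X_0$ with non-zero first cohomology is $V(1)^{[1]}\otimes V(3)$. So $D^\circ=B_3$, and $H^1(X,\g)$ is the spin module $\mathbf8$.

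In all three cases $\cN$ is the quadric of singular vectors, and $\cN\setminus\{0\}$ is the $D^\circ$-orbit of a highest weight vector $v$, of weight $\nu$ say. The vector $\omega_m(v)$ has weight $m\nu$. For $m\ge2$ this is not a weight of $D^\circ$ on $\g$, so it is not a weight on $H^2(X,\g)$. Hence $\omega(v)=0$. By Theorem \ref{thm:linear}, there is exactly one class of homomorphisms with non-$G$-cr image and semisimplification $\rho_0$, and its connected centraliser is the connected stabiliser of $v$. The results are in Table \ref{tab:examples}, and agree with \cite[\S10]{LT}.

\begin{table}[htbp]
\centering
\caption{Non-$G$-cr subgroups as null vectors}\label{tab:examples}
\vspace{6pt}
\begin{tabular}{llllcl}
\hline
$G$ & $p$ & $X$ & $D^\circ$ & $\dim H^1(X,\g)$ & $C_G(\rho_v(X))^\circ$\\ \hline
$E_7$ & $7$ & $G_2$ & $A_1$ & $3$ & $U_1$\\
$E_8$ & $7$ & $G_2$ & $G_2$ & $7$ & $U_5A_1$\\
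$E_7$ & $5$ & $A_1$ & $B_3$ & $8$ & $U_6A_2$\\ \hline
\end{tabular}
\end{table}

\end{document}
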